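\documentclass[11pt]{article}
\usepackage{times,amsfonts,amssymb,amsthm,amsmath}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RPcc}[1]{\ensuremath{\mathsf{RP}_{#1}^{cc}}}
\newcommand{\NPcc}[1]{\ensuremath{\mathsf{NP}_{#1}^{cc}}}
\newcommand{\BPPcc}[1]{\ensuremath{\mathsf{BPP}_{#1}^{cc}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\corr}{\mathrm{corr}}
\newcommand{\Lift}[2]{\mathrm{Lift}({#1},{#2})}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\oy}{\overline{y}}

\begin{document}

\title{Explicit separations of the NOF classes NP and BPP\\ with linear lower bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every number $k$ of players we construct an explicit function whose
randomized number-on-forehead complexity is $\Theta(\ell)$, where
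$\ell = n/2^k + \log n$, and whose nondeterministic complexity is
$O(\log^3 \ell)$. The lower bound holds even if the players share
entanglement. It is optimal for constant $k$, and for $k \le n^{O(1)}$ it
matches the best bound known for any explicit function. The strongest earlier
bound for an explicit function in NP was $\Omega(n/4^k k^2)^{1-\delta}$, for
any constant $\delta>0$.
\end{abstract}

\section{Introduction}

The number-on-forehead (NOF) model of Chandra, Furst and Lipton~\cite{cfl} has
$k$ players and $k$ input strings of $n$ bits. Player $i$ knows every string
except the $i$-th, and the players must compute a function of all the strings
while broadcasting as few bits as possible. Lower bounds in this model carry
over to circuits, branching programs and proof systems, and they are hard to
obtain. For explicit functions the record is $\Omega(n/2^k)$, due to Babai,
Nisan and Szegedy~\cite{bns}. Between $\log n$ and $n^{O(1)}$ players, only
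bounds of order $\log n$ are known~\cite{bdpw,ps}.

The classes \RPcc{k}, \BPPcc{k} and \NPcc{k} consist of the functions that have
protocols of cost $(\log n)^{O(1)}$ with one-sided error, with two-sided error
and with nondeterminism. The lower bounds for Set-Disjointness
in~\cite{ls,ca} gave $\NPcc{k} \not\subset \BPPcc{k}$ for
$k = o(\log\log n)$. David and Pitassi~\cite{dp} extended this to
$k \le \delta \log n$ for every $\delta<1$. Their function is non-explicit, and
has nondeterministic complexity $O(\log n)$ and randomized complexity
$n^{\Omega(1)}$. David, Pitassi and Viola~\cite{dpv} obtained the same with an
explicit function. Sherstov raised the lower bound first to
$\Omega(\sqrt n/2^k k)$~\cite{she-dir} and then to
$\Omega(n/4^k k^2)^{1-\delta}$ for any constant $\delta>0$~\cite{she-dnf},
still with nondeterministic complexity $O(\log n)$. These two bounds are trivial
once $k \ge \frac12 \log n$. For the opposite non-inclusion,
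$\BPPcc{k} \not\subset \NPcc{k}$, an explicit linear lower bound is now known
for each fixed $k$~\cite{bpp-np}, following~\cite{klm}. To our knowledge, no
explicit function in \NPcc{k} was known to need linear randomized communication,
even for $k=3$.

We prove the following. Here $N_k$ and $R_k$ denote nondeterministic and
randomized complexity, and \emph{explicit} means computable in time polynomial
in $kn$.

\begin{theorem}[Main Theorem]
\label{main-thm}
Let $n$ be sufficiently large, let $k \ge 2$ be arbitrary, and put
$\ell = n/2^k + \log n$.
\begin{itemize}
\item[(i)] There is an explicit function $F$ with $N_k(F) = O(\log^3 \ell)$ and
$R_k(F) = \Theta(\ell)$.
\item[(ii)] For every constant $\delta>0$ there is an explicit function $F$ with
$N_k(F) = O(\log \ell)$ and $R_k(F) = \Omega(\ell^{1-\delta})$.
\end{itemize}
The implied constants do not depend on $k$. Both lower bounds hold even if the
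players share an arbitrary entangled state.
\end{theorem}

So for each fixed $k$, the class \NPcc{k} contains an explicit function whose
randomized complexity has the largest possible order. The non-inclusion
$\NPcc{k} \not\subset \BPPcc{k}$, and with it $\NPcc{k} \ne \RPcc{k}$, has an
explicit witness whenever $k \le \log n - \omega(\log\log n)$. For larger $k$
the theorem does not separate the classes, but it still gives an explicit
exponential gap between the two measures.

Trying every guess shows that $R_k(F) \le 2^{O(N_k(F))}$, so a lower bound of
$\Omega(\ell)$ forces $N_k(F)=\Omega(\log \ell)$. The ideal statement would
therefore have $O(\log \ell)$ and $\Omega(\ell)$ for the same explicit function.
We do not prove this. Part (i) loses in the power of the logarithm, and part
(ii) loses a factor $\ell^{\delta}$.

The obstacle to a linear bound lies in the choice of base function. The
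separation in~\cite{dp} uses the inputs of all players but one to select $m$ bits
of the remaining input, and applies a base function $f$ to these bits. A small DNF
for $f$ gives a cheap nondeterministic protocol. The generalized discrepancy
method gives a randomized lower bound proportional to the approximate degree of
$f$. For $f=\OR$ this degree is only $\Theta(\sqrt m)$. Bun and Thaler~\cite{bt}
and Sherstov~\cite{she-dnf} built DNFs of approximate degree $m^{1-\delta}$ by
applying a hardness amplification step a constant number of times. Reaching
degree $\Omega(m)$ in this way takes about $\log\log m$ steps, so each step
must be very cheap.

Our step is to split every input symbol into two random shares, label the shares,
and shuffle them. This is the split-and-mix encoding that Ishai, Kushilevitz,
Ostrovsky and Sahai~\cite{ikos} used in cryptography. It only doubles the number
of symbols in a certificate. We show that it reduces the ratio of input length to
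approximate degree from $r$ to roughly $r^{2/3}$, until $r$ is a constant.

It remains to select the $m$ bits explicitly, losing no more than a factor $2^k$.
We read the selection off the product of the inputs in the field
$\mathbb{F}_{2^n}$, whose multiparty discrepancy was bounded by Ford and
G\'al~\cite{fg}. One application of the Cauchy--Schwarz inequality then reduces
the analysis to the two-party pattern matrices of Sherstov~\cite{she-pm}.

\section{Definitions and Notation}

\subsection{Communication Complexity}

We use the NOF model of~\cite{cfl}, with complexity classes defined as
in~\cite{bfs}. The players write one bit at a time on a blackboard. The contents
of the board determine who writes next, when the protocol stops, and what it
outputs. The final contents are the \emph{transcript}, and the \emph{cost} is the
length of the longest transcript. Functions take values in $\{-1,1\}$, with $-1$
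standing for \emph{true}.

A \emph{randomized protocol} is a distribution over deterministic protocols.
We write $R_k(F)$ for the least cost of one that errs with probability at most
$1/3$ on each input. A \emph{nondeterministic protocol} starts with a guess
written on the board, which counts towards the cost. It must accept for some guess
exactly when $F=-1$. The least cost of such a protocol is $N_k(F)$.

In a \emph{pure entangled protocol}, each player holds one register of a unit
vector $\psi$ in a tensor product of finite-dimensional Hilbert spaces. The
vector does not depend on the input. The speaker obtains the next bit by a
measurement of his own register, chosen according to the board and the inputs he
sees. An \emph{entangled protocol} is a distribution over pure ones. This model
contains randomized protocols. By teleportation it also simulates quantum
messages, at twice the cost.

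A \emph{contraction} is an operator of norm at most 1. In a pure entangled
protocol, the probability of a fixed transcript is a function of the input of the
form
\begin{equation}
\label{transcript-eq}
\Gamma = \Big\langle \psi, \Big( \bigotimes_i E_i \Big) \psi \Big\rangle ,
\end{equation}
where $E_i$ is a contraction that does not depend on the $i$-th input. Indeed,
$E_i = K_i^\dagger K_i$, where $K_i$ is the product of the measurement operators
that player $i$ applies along the transcript. If player $i$ is silent then
$E_i = I$. A reader interested only in randomized protocols may take all
registers one-dimensional and $E_i \in \{0,1\}$. Then $\Gamma$ is the indicator
of a cylinder intersection.

\subsection{Notation}

Logarithms are to base 2, and $[1,t] = \{1,\dots,t\}$. As in~\cite{dp}, it is
convenient from now on to have $k+1$ players, with $k\ge1$. Player 0 has
$x \in \{0,1\}^n$ on his forehead, and players $1,\dots,k$ have
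$\oy = (y_1,\dots,y_k)$.

Let $2m \le n$. A \emph{mask} is a pair
$M = (\pi,\omega) \in \{0,1\}^m \times \{0,1\}^m$. We write $x|M$ for the $m$-bit
string whose $i$-th bit is $x_{2i-1+\pi_i} \oplus \omega_i$. Thus a mask picks
one bit from each of $m$ pairs and possibly negates it.

Identify $\{0,1\}^n$ with $\mathbb{F}_{2^n}$ by means of an irreducible
polynomial, which can be found in deterministic polynomial time~\cite{shoup}.
Put $\hat y = y$ for $y \ne 0$, and $\hat 0 = 1$. Our \emph{masking function} is
\[
\phi(\oy) = \text{the first $2m$ bits of the product }
\hat y_1 \hat y_2 \cdots \hat y_k .
\]
For a \emph{base function} $f : \{0,1\}^m \to \{-1,1\}$, let
$\Lift{f}{\phi}(x,\oy) = f(x|\phi(\oy))$.

\subsection{Correlation, Fourier Representation and Degree}

For a distribution $\mu$, let $\corr_\mu(f,g) = \E_{z \sim \mu}[f(z)g(z)]$.
Expectations are uniform unless another distribution has been specified. Let
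$\chi_S(x) = (-1)^{\sum_{i \in S} x_i}$. A function $h$ from $\{0,1\}^n$ to a
Hilbert space has Fourier coefficients $h_S = \E_x[\chi_S(x)h(x)]$, and
Parseval's identity reads $\sum_S \|h_S\|^2 = \E_x \|h(x)\|^2$.

We need degree over a general finite alphabet $\Sigma$. A function
$p : \Sigma^t \to \mathbb{R}$ has \emph{degree at most $d$} if it is a sum of
functions that each depend on at most $d$ coordinates. Here $d$ need not be an
integer. For $\Sigma=\{0,1\}$ this is the usual notion. The
\emph{approximate degree} $\deg_\epsilon(f)$ is the least degree of a function
that is within $\epsilon$ of $f$ at every point.

\subsection{Lists of Shares}
\label{lists-sec}

Let $\Sigma = \{0,1\}^b$ and $t \ge 1$. An \emph{item} is a triple $(i,e,\sigma)$
in $U = [1,t] \times \{0,1\} \times \Sigma$. We call $i$ its \emph{index} and
$(i,e)$ its \emph{label}. A \emph{list} is a string of length $16t$ over an
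alphabet that contains $U$, a \emph{blank} symbol $\bot$, and possibly other
symbols.

For $z \in \Sigma^t$, the random list $\Enc(z)$ is obtained as follows.
Independently for each $i$, choose a uniformly random pair $(\sigma_0,\sigma_1)$
with $\sigma_0 \oplus \sigma_1 = z_i$, and form the items $(i,0,\sigma_0)$ and
$(i,1,\sigma_1)$. Arrange these $2t$ items and $14t$ blanks in uniformly random
order.

A list has a \emph{conflict} if two of its positions hold items with the same
label. For a list $X$ without conflicts we define $\Dec(X) \in \Sigma^t$. Its
$i$-th symbol is $\sigma_0 \oplus \sigma_1$ if $X$ contains items
$(i,0,\sigma_0)$ and $(i,1,\sigma_1)$, and is zero if one of the two labels is
missing. The list $\Enc(z)$ never has a conflict, and $\Dec(\Enc(z)) = z$.

\section{Statement of Results}

We prove two technical theorems. The first supplies the base function, and the
second turns its approximate degree into a communication bound.

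\begin{theorem}
\label{base-thm}
Let $m$ be sufficiently large and let $1 \le L \le 2\log\log m$ be an integer.
There is a function $f : \{0,1\}^m \to \{-1,1\}$, computable in time $m^{O(1)}$,
such that
\begin{itemize}
\item[(a)] $f$ has a DNF with at most $2^w$ terms, each of width at most $w$,
for an integer $w = O(2^L L \log m)$; and
\item[(b)] $\deg_{5/6}(f) = \Omega\big(m^{1-0.7^L}\big)$.
\end{itemize}
The implied constants are absolute.
\end{theorem}

\begin{theorem}
\label{lift-thm}
Let $f : \{0,1\}^m \to \{-1,1\}$ and $d = \deg_{5/6}(f)$. Let $1 \le J \le k$ and
$n \ge 3m \cdot 2^J$. Consider an entangled protocol for $\Lift{f}{\phi}$ with
error at most $1/3$, in which at most $J$ of the players $1,\dots,k$ speak in any
one transcript. Its cost is at least $d/2 - 4$.
\end{theorem}

\begin{proof}[Proof of Main Theorem~\ref{main-thm} from
Theorems~\ref{base-thm} and~\ref{lift-thm}]
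With $k+1$ players, $\ell = n/2^{k+1} + \log n$. If $n/2^k \ge \log n$, take
$J = k$ and $m = \lfloor n/(3 \cdot 2^k) \rfloor$. Otherwise
$k > \log n - \log\log n$, and we take $J = \lfloor \frac12 \log n \rfloor$ and
$m = \lfloor \log n \rfloor$. In both cases, for large $n$, we have $J \le k$,
$n \ge 3m \cdot 2^J$ and $m = \Theta(\ell)$. Let $f$ be given by
Theorem~\ref{base-thm}, for a value of $L$ chosen below. The function
$F = \Lift{f}{\phi}$ is explicit.

In the first case, Theorem~\ref{lift-thm} applies to every protocol for $F$. In
the second it applies to every protocol of cost at most $J$, and $J = \Omega(m)$.
So every entangled protocol for $F$ with error at most $1/3$ has cost
$\Omega(m^{1-0.7^L})$. In the other direction, $R_{k+1}(F) \le 2m+1$: player 1
writes the first $2m$ bits of $x$, and player 0 announces the answer.

For the nondeterministic protocol, guess a term of the DNF, together with the
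mask bits $\pi_i,\omega_i$ for each variable $i$ of that term. Player 0 checks the
guessed bits against $\phi(\oy)$. Player 1 checks that the values
$x_{2i-1+\pi_i} \oplus \omega_i$ satisfy the term. Some guess passes both checks
exactly when $F = -1$. Hence $N_{k+1}(F) \le 3w+2$.

For (ii), let $L$ be a constant with $0.7^L \le \delta$, so that $w = O(\log m)$.
For (i), let $L = \lceil \log\log m / \log(10/7) \rceil$. Then
$0.7^L \log m \le 1$, so $m^{1-0.7^L} \ge m/2$. Since $1/\log(10/7) < 1.95$, we
have $L\le 2\log\log m$ for large $m$, and $2^L = O(\log^{1.95} m)$. Thus
$w = O(\log^3 m)$.
\end{proof}

\section{Proof of Main Result}

The plan of starting from $\OR$ and repeatedly re-encoding the input as a list is
due to Bun and Thaler~\cite{bt}. One round of their construction multiplies the
input length by $O(\log^4 m)$ and the DNF width by $O(\log^2 m)$. We work over
large alphabets and convert to bits only once, at the end. One round then
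multiplies the number of symbols by 16 and the certificate size by 2. The passage
from degree to communication follows the outline of~\cite{ls,ca,dp}, but the
discrepancy is bounded differently.

\subsection{Overview of Proof}

Let $p$ be a bounded function of degree $s$ on lists. The main step is to show
that $z \mapsto \E[p(\Enc(z))]$ is close to a function of much smaller degree.

We use the fact that $p$ is also bounded on lists that are not encodings. Keep a
$1/u$ fraction of the indices and repeat each of their shares about $u$ times.
The expected number of items is unchanged, but the expected number of matching
pairs of shares grows by a factor $u$. These lists play the role of the many-to-one
inputs in the collision bound of Aaronson and Shi~\cite{as}. With geometric
multiplicities the average of $p$ is essentially a polynomial in $u$, and $u=1$
gives exactly the encoding. The polynomial stays bounded for $u$ up to a value
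$a$ of about $t/s$.

The encoding thus lies at the end of an interval of length about $a$. Within
constant distance of that end, a bounded polynomial of degree $s$ grows no faster
than one of degree $O(s/\sqrt a)$. We add a second parameter, which controls how
many pairs of shares carry information about $z$. It turns this growth bound
into a bound on the degree in $z$.

For Theorem~\ref{lift-thm} we remove player 0 by the Cauchy--Schwarz inequality.
The remaining players cannot tell $\phi(\oy)$ from an independent random mask.
For an independent mask, the bound follows from Parseval's identity.

\subsection{Proof of Theorem~\ref{base-thm}}

We use two published facts. The second follows from any explicit family of
asymptotically good binary linear codes, by passing to a subcode, repeating
coordinates and padding with zeros.

\begin{lemma}[Nisan and Szegedy~\cite{ns}]
\label{or-lem}
The $\OR$ function on $t$ bits has $\deg_{9/10}(\OR) = \Omega(\sqrt t)$.
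\end{lemma}

\begin{lemma}[Justesen~\cite{jus}]
\label{code-lem}
There is an integer constant $C$ with the following property. For every $b$, one
can construct in time $b^{O(1)}$ a $b \times Cb$ matrix $B$ over $\mathbb{F}_2$ in
which the sum of any nonempty set of rows has Hamming weight at least $b$.
\end{lemma}

The next lemma is the amplification step. It uses the notation of
Section~\ref{lists-sec} and is proved in Section~\ref{lemmas-sec}. None of its
bounds depends on the size of $\Sigma$.

\begin{lemma}[Degree Reduction Lemma]
\label{reduction-lem}
Let $d>0$ and suppose that $r = t/d \ge 8$. Let
$p : (U \cup \{\bot\})^{16t} \to [-1,1]$ have degree at most
$t/(36\, r^{2/3} \log r)$. Then there is a function $q : \Sigma^t \to \mathbb{R}$
of degree at most $d$ such that, for all $z \in \Sigma^t$,
\[
\big| \E[p(\Enc(z))] - q(z) \big| \le 3 \cdot 2^{-d}.
\]
\end{lemma}

\paragraph{The function.}
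For $0 \le j \le L$, let $b_j = 1 + j(\lceil \log m \rceil + 2)$ and
$\Sigma_j = \{0,1\}^{b_j}$. Put
\[
b = b_L, \qquad t_0 = \left\lfloor \frac{m}{16^L\, C b} \right\rfloor,
\qquad t_j = 16^j t_0 .
\]
Since $16^L \le \log^8 m$, for large $m$ we have $t_0 \ge \sqrt m$ and
$m/2 \le Cb\,t_L \le m$.

We identify an item $(i,e,\sigma) \in [1,t_j] \times \{0,1\} \times \Sigma_j$ with
the element of $\Sigma_{j+1}$ that consists of a 1, the bit $e$, the number $i-1$
written on $\lceil \log m \rceil$ bits, and $\sigma$. The blank is the zero string.
Thus items are nonzero, and the elements of $\Sigma_{j+1}^{t_{j+1}}$ are lists
for the parameters $\Sigma_j$ and $t_j$. Define
$f_j : \Sigma_j^{t_j} \to \{-1,1\}$ by $f_0 = \OR$ and
\[
f_{j+1}(X) =
\begin{cases}
-1 & \text{if $X$ has a conflict,}\\
f_j(\Dec(X)) & \text{otherwise.}
\end{cases}
\]
In particular, $f_{j+1}(\Enc(z)) = f_j(z)$ with probability 1.

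Finally, let $B$ be the matrix of Lemma~\ref{code-lem}. Cut the first $Cb\,t_L$
bits of an $m$-bit string $\xi$ into blocks $\xi_1,\dots,\xi_{t_L}$ of $Cb$ bits,
and set
\[
f(\xi) = f_L(B\xi_1, \dots, B\xi_{t_L}).
\]
Decoding one level at a time computes $f$ in polynomial time.

\paragraph{Proof of (a).}
We claim that whenever $f_j(z) = -1$, there is a set $S$ of at most $2^j$
positions, all nonzero in $z$, such that $f_j = -1$ on every string that agrees
with $z$ on $S$. For $j=0$, take a position holding a 1.

Now suppose that $f_{j+1}(X) = -1$. If $X$ has a conflict, take the two positions
involved. Otherwise let $S$ be the set that the claim gives for $z = \Dec(X)$. For
$i \in S$ we have $z_i \ne 0$, so both labels $(i,0)$ and $(i,1)$ occur in $X$.
Take the $2|S|$ positions that hold them. A list that agrees with $X$ there either
has a conflict, or decodes to a string that agrees with $z$ on $S$. In both cases
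$f_{j+1} = -1$ on it, which proves the claim.

It follows that $f$ is a disjunction of terms that each fix at most $2^L$ blocks.
Such a term has width at most $2^L Cb$, and there are at most
$((t_L+1)2^{Cb})^{2^L}$ of them. Since $b = O(L \log m)$, this gives (a).

\paragraph{Proof of (b).}
Fix a constant $r_* \ge 8$ with two properties. First,
$r^{0.7} \ge 576\, r^{2/3} \log r$ for all $r \ge r_*$. Second,
$\deg_{9/10}(\OR) > \sqrt t/r_*$ for $\OR$ on any number $t$ of bits, which is
possible by Lemma~\ref{or-lem}. Put
\[
r_j = r_* \cdot t_0^{\,0.7^j/2}, \qquad d_j = t_j/r_j .
\]
Then $d_j \ge d_0 = \sqrt{t_0}/r_*$. Also $r_j\ge r_*$ and
$r_{j+1} \ge r_j^{0.7}$, so
\begin{equation}
\label{step-eq}
d_{j+1} = \frac{16\,t_j}{r_{j+1}} \le \frac{t_j}{36\, r_j^{2/3} \log r_j}.
\end{equation}
Let $\epsilon_j = 5/6 + 6(L-j)2^{-d_0}$. Since $d_0 \ge m^{1/4}/r_*$, every
$\epsilon_j$ is at most $9/10$ when $m$ is large.

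We show by induction that $\deg_{\epsilon_j}(f_j) > d_j$. For $j=0$ this holds by
the choice of $r_*$. Suppose that $p$ has degree at most $d_{j+1}$ and is within
$\epsilon_{j+1}$ of $f_{j+1}$. Then $|p| \le 2$, and $\E[p(\Enc(z))]$ is within
$\epsilon_{j+1}$ of $f_j(z)$ for every $z$. By~(\ref{step-eq}),
Lemma~\ref{reduction-lem} applies, with $t=t_j$ and $d=d_j$, to the restriction of
$p/2$ to lists of items and blanks. It yields a function $2q$ of degree at most
$d_j$ that is within $\epsilon_{j+1} + 6 \cdot 2^{-d_j} \le \epsilon_j$ of $f_j$.
This contradicts the induction hypothesis. We conclude that
$\deg_{5/6}(f_L) > d_L$.

Now let $p$ be a polynomial of degree $D$ on $\{0,1\}^m$ that is within $5/6$ of
$f$. The rows of $B$ are linearly independent. So, given $z \in \Sigma_L^{t_L}$,
we may choose the blocks $\xi_i$ independently and uniformly subject to
$B\xi_i = z_i$, and set the unused bits to 0. The function
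$z \mapsto \E[p(\xi)]$ is within $5/6$ of $f_L$.

A character of one block averages to zero over a coset of the kernel of $B$,
unless its index set lies in the row space of $B$. In that case the index set is
empty or has size at least $b$. So each character of $p$ that survives the
averaging involves at most $D/b$ blocks. Hence $D/b > d_L$, and
\[
D > \frac{b\,t_L}{r_L} \ge \frac{m^{1-0.7^L}}{2C r_*}.
\]
This proves Theorem~\ref{base-thm}. \qed

\subsection{Proof of Theorem~\ref{lift-thm}}

We begin with the dual description of approximate degree.

\begin{lemma}[Orthogonality Lemma, see~\cite{she-pm}]
\label{orth-lem}
Let $f : \{0,1\}^m \to \{-1,1\}$ and $d = \deg_{5/6}(f)$. There are a function
$g : \{0,1\}^m \to \{-1,1\}$ and a distribution $\mu$ on $\{0,1\}^m$ such that
$\corr_\mu(f,g) \ge 5/6$, and $\corr_\mu(g,\chi_T) = 0$ whenever $|T| < d$.
\end{lemma}

Fix such $g$ and $\mu$, and put $\nu(z) = 2^m \mu(z) g(z)$. Then
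$\E_z|\nu(z)| = 1$. Hence $|\nu_T| \le 1$ for all $T$, and $\nu_T = 0$ for
$|T|<d$. For every mask $M$ the string $x|M$ is uniform when $x$ is. Writing
$F = \Lift{f}{\phi}$, we therefore have
\begin{equation}
\label{corr-eq}
\E_x |\nu(x|M)| = 1 \quad\text{for every $M$}, \qquad
\E_{x,\oy}\big[ \nu(x|\phi(\oy))\, F(x,\oy) \big] \ge 5/6 .
\end{equation}

We need two more lemmas, both proved in Section~\ref{lemmas-sec}. The first is the
pattern matrix bound of~\cite{she-pm}, stated for vector-valued functions. The
second is an operator form of the discrepancy bound for field
multiplication~\cite{fg}. Its proof is the repeated Cauchy--Schwarz argument
of~\cite{bns}. Arguments of this kind were applied to entangled strategies
in~\cite{bbbll}.

\begin{lemma}
\label{uniform-lem}
Let $h$ map $\{0,1\}^n$ into the unit ball of a Hilbert space. For a uniformly
random mask $M$,
\[
\E_M \big\| \E_x[ \nu(x|M)\, h(x) ] \big\|^2 \le 2^{-d}.
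\]
\end{lemma}

\begin{lemma}
\label{field-lem}
Let $1 \le J \le k$ and $2^J \le n$. For $i \in [1,k]$, let $A_i(\oy)$ be a
contraction that does not depend on $y_i$, and suppose that all but at most $J$ of
the $A_i$ are identically $I$. Then for every mask $M$,
\[
\Big\| \E_{\oy} \Big[ \big( 1_{\phi(\oy) = M} - 4^{-m} \big)\,
A_1(\oy) \otimes \dots \otimes A_k(\oy) \Big] \Big\| \le 4 \cdot 2^{-n/2^J}.
\]
\end{lemma}

Consider a protocol of cost $c$ as in the theorem. Its expected output is within
$2/3$ of $F$ at every input. By~(\ref{corr-eq}), the product of this expected
output with $\nu(x|\phi(\oy))$ has mean at least $5/6 - 2/3 = 1/6$. By averaging,
the same holds for one of the pure protocols in its support. The expected output
of that protocol is a signed sum of at most $2^c$ transcript probabilities. So
some $\Gamma$ of the form~(\ref{transcript-eq}) satisfies
\begin{equation}
\label{disc-eq}
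\Delta := \big| \E_{x,\oy}[ \nu(x|\phi(\oy))\, \Gamma(x,\oy) ] \big|
\ge 2^{-c}/6,
\end{equation}
and at most $J$ of its operators $E_1,\dots,E_k$ are not identically $I$.

Let $Q_x(\oy) = I \otimes E_1 \otimes \dots \otimes E_k$, evaluated at the input
$(x,\oy)$, and define
\[
V(\oy,M) = \big\| \E_x[ \nu(x|M)\, Q_x(\oy)\psi ] \big\|^2
= \E_{x,x'} \big[ \nu(x|M)\,\nu(x'|M)\,
\langle \psi, Q_{x'}(\oy)^\dagger Q_x(\oy) \psi \rangle \big].
\]
The contraction $E_0$ does not depend on $x$, so the Cauchy--Schwarz inequality
gives $\Delta^2 \le \E_{\oy}[V(\oy,\phi(\oy))]$. We split this expectation as
\[
\E_{\oy}[V(\oy,\phi(\oy))] = \E_{\oy} \E_M [V(\oy,M)]
+ \sum_M \E_{\oy}\big[ (1_{\phi(\oy)=M} - 4^{-m})\, V(\oy,M) \big].
\]
The first term is at most $2^{-d}$, by Lemma~\ref{uniform-lem} applied for each
$\oy$ to $h(x) = Q_x(\oy)\psi$.

For fixed $x$ and $x'$, the operator $Q_{x'}(\oy)^\dagger Q_x(\oy)$ is the
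identity on register 0, tensored with a product of the kind in
Lemma~\ref{field-lem}. By that lemma and~(\ref{corr-eq}), each of the $4^m$
summands is at most $4 \cdot 2^{-n/2^J} \le 4 \cdot 2^{-3m}$ in absolute value.
Since $d \le m$, we obtain
\[
\Delta^2 \le 2^{-d} + 4 \cdot 2^{-m} \le 5 \cdot 2^{-d}.
\]
Together with~(\ref{disc-eq}), this gives
$c \ge d/2 - \log(6\sqrt5) \ge d/2 - 4$. \qed

\section{Proofs of Lemmas}
\label{lemmas-sec}

The proof of the Degree Reduction Lemma uses a classical inequality of Bernstein
(see~\cite[Chapter~4]{dl}). If a complex polynomial $R$ of degree at most $s$
satisfies $|R| \le 1$ on the real interval $[-1,1]$, then
$|R(\zeta)| \le \max_{\pm} |\zeta \pm \sqrt{\zeta^2-1}|^s$ for all complex
$\zeta$. When $|\zeta - 1| = \rho$, both numbers $|\zeta \pm \sqrt{\zeta^2-1}|$ are
at most
\[
1 + \rho + \sqrt{2\rho+\rho^2} = \exp(\operatorname{arccosh}(1+\rho))
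\le \exp(\sqrt{2\rho}).
\]
After an affine change of variable, we get the following for every complex
polynomial $R$ of degree at most $s$, every $\Lambda>0$ and every complex $\zeta$:
\begin{equation}
\label{bernstein-eq}
|R(\zeta)| \le \exp\Big( 2s\sqrt{|\zeta-1|/\Lambda} \Big)
\cdot \max_{1 \le \alpha \le 1+\Lambda} |R(\alpha)| .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{reduction-lem}]
Let $s$ be the degree of $p$ and put $a = r^{2/3}$. Since $r\ge8$ and
$t/a=d\sqrt a$, the hypothesis on $s$ gives
\begin{equation}
\label{param-eq}
a \ge 4, \qquad s \log(24a) \le t/a, \qquad 36 s \le d\sqrt a .
\end{equation}

\medskip\noindent
\emph{Step 1: symmetrization.} This step follows Ambainis~\cite{amb}. For vectors
$\theta,v$ of nonnegative integers indexed by $U$, write
$|\theta| = \sum_\tau \theta_\tau$ and
$\binom{\theta}{v} = \prod_\tau \binom{\theta_\tau}{v_\tau}$. For
$|\theta| \le 16t$, let $P(\theta)$ be the average of $p$ over the lists that
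contain exactly $\theta_\tau$ copies of each item $\tau$ and are blank elsewhere.
Then $|P(\theta)| \le 1$.

The indicator that a position is blank equals 1 minus the sum of the indicators
that it holds each item. So $p$ is a linear combination of indicators of events
that prescribe items at no more than $s$ positions. If such an event prescribes
each item $\tau$ at $v_\tau$ positions, its probability is $\binom{\theta}{v}$
times a factor that does not depend on $\theta$. Hence, for some real numbers
$c_v$,
\begin{equation}
\label{newton-eq}
P(\theta) = \sum_{|v| \le s} c_v \binom{\theta}{v}.
\end{equation}
We use~(\ref{newton-eq}) to define $P(\theta)$ also when $|\theta| > 16t$. Its
growth there can be bounded by interpolation, as in Razborov and
Sherstov~\cite{rs}. Taking finite differences at 0 gives
$c_v = \sum_{\theta \le v} (-1)^{|v|-|\theta|} \binom{v}{\theta} P(\theta)$. As
$s \le 16t$, this implies $|c_v| \le 2^{|v|}$. By Vandermonde's identity, for all
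$\theta$,
\begin{equation}
\label{growth-eq}
|P(\theta)| \le \sum_{j \le s} 2^j \binom{|\theta|}{j}.
\end{equation}

\medskip\noindent
\emph{Step 2: a two-parameter family.} For real $u \ge 1$, let $Y$ be geometric on
$\{1,2,\dots\}$ with mean $u$. For $\kappa \ge 0$ with $(u-1)\kappa<1$,
\begin{equation}
\label{geom-eq}
\E\big[(1+\kappa)^Y\big] = 1 + \frac{u\kappa}{1-(u-1)\kappa},
\qquad\text{and so}\qquad
\E\binom{Y}{j} = u(u-1)^{j-1} \quad (j \ge 1).
\end{equation}
For $u=1$ we have $Y=1$, and we read $0^0$ as 1.

Fix $z \in \Sigma^t$. Let $\alpha,\beta \ge 0$ with $u = \alpha+\beta \ge 1$. We
draw a random vector $\theta$ by treating the indices $i \in [1,t]$ independently.
\begin{itemize}
\item With probability $1-1/u$, no item has index $i$.
\item With probability $\alpha/u^2$, choose $(\sigma_0,\sigma_1)$ uniformly subject
to $\sigma_0 \oplus \sigma_1 = z_i$.
\item With probability $\beta/u^2$, choose $(\sigma_0,\sigma_1)$ uniformly from
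$\Sigma^2$.
\end{itemize}
In the last two cases, the multiplicities of $(i,0,\sigma_0)$ and $(i,1,\sigma_1)$
are independent copies of $Y$, and no other item has index $i$. Let
$H_z(\alpha,\beta) = \E[P(\theta)]$. Observe that $H_z(1,0) = \E[p(\Enc(z))]$.

By independence, $\E\binom{\theta}{v}$ is a product of $t$ factors. The $i$-th
factor is determined by the part $v^{(i)}$ of $v$ on the items of index $i$.
By~(\ref{geom-eq}), it has the following values.
\begin{itemize}
\item It is $1$ if $v^{(i)} = 0$.
\item It is $(u-1)^{j-1}/|\Sigma|$ if $v^{(i)}$ has a single nonzero entry $j$.
\item If $v^{(i)}$ has exactly two nonzero entries $j$ and $j'$, at items
$(i,0,\sigma)$ and $(i,1,\sigma')$, it is
\[
\left( \frac{\alpha \cdot 1_{\sigma \oplus \sigma' = z_i}}{|\Sigma|}
+ \frac{\beta}{|\Sigma|^2} \right) (u-1)^{j+j'-2}.
\]
\item It is $0$ in all other cases, since two different items with the same label
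never occur together.
\end{itemize}
Each factor is a polynomial in $\alpha,\beta$ of degree at most $|v^{(i)}|$.
By~(\ref{newton-eq}), $H_z$ is a polynomial of degree at most $s$, and we use this
polynomial to define $H_z$ at complex arguments.

On the line $(\alpha,\beta) = (\zeta,1-\zeta)$ we have $u=1$. There the $i$-th
factor is a constant independent of $z$, plus $\zeta$ times a function of $z_i$.
Therefore
\begin{equation}
\label{line-eq}
H_z(\zeta,1-\zeta) = \sum_{j=0}^{s} q_j(z)\, \zeta^j,
\qquad\text{where $q_j:\Sigma^t\to\mathbb{R}$ has degree at most $j$.}
\end{equation}

\medskip\noindent
\emph{Step 3: $|H_z(\alpha,\beta)| \le 2$ whenever $\alpha,\beta \ge 0$ and
$1 \le \alpha+\beta \le a$.} Let $\kappa = 1/(4a)$, so that $u\kappa \le 1/4$.
By~(\ref{geom-eq}), $\E[(1+\kappa)^Y] \le 1 + \frac43 u\kappa$, and the square of
this is at most $1+4u\kappa$. Thus each index contributes to
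$\E[(1+\kappa)^{|\theta|}]$ a factor of at most
\[
\Big(1-\frac1u\Big) + \frac{1+4u\kappa}{u} = 1+4\kappa \le (1+\kappa)^4,
\]
and $\E[(1+\kappa)^{|\theta|}] \le (1+\kappa)^{4t}$.

Suppose that $|\theta| > 16t$. Using~(\ref{growth-eq}) and
$(1+\kappa/3)^2 \le 1+\kappa$,
\[
|P(\theta)| \le \Big(\frac{6}{\kappa}\Big)^s \Big(1+\frac{\kappa}{3}\Big)^{|\theta|}
\le (24a)^s (1+\kappa)^{|\theta|/2}
\le (24a)^s (1+\kappa)^{|\theta|-8t}.
\]
So these vectors contribute to $\E|P(\theta)|$ at most
\[
(24a)^s (1+\kappa)^{-4t} \le (24a)^s\, 2^{-t/a} \le 1,
\]
where we used $1+\kappa \ge 2^\kappa$ and~(\ref{param-eq}). The vectors with
$|\theta| \le 16t$ also contribute at most 1.

\medskip\noindent
\emph{Step 4: truncation.} By Step 3, $|H_z| \le 2$ on the real square
$1\le\alpha,\beta\le a/2$. Its side is $\Lambda = a/2-1 \ge a/4$. Let $\zeta$ be
complex with $|\zeta| = 4$. Both $\zeta$ and $1-\zeta$ are within distance 5 of 1.
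We apply~(\ref{bernstein-eq}) in the variable $\alpha$, for each real $\beta$
between 1 and $a/2$, and then to the polynomial $\beta \mapsto H_z(\zeta,\beta)$.
With~(\ref{param-eq}), this gives
\[
|H_z(\zeta,1-\zeta)| \le 2\exp\big(4s\sqrt{20/a}\big)
\le 2\exp\big(18s/\sqrt a\big) \le 2\exp(d/2) \le 2 \cdot 2^d .
\]
Cauchy's estimate, applied to~(\ref{line-eq}), yields
$|q_j(z)| \le 2 \cdot 2^d \cdot 4^{-j}$.

Let $q = \sum_{j \le d} q_j$, which has degree at most $d$. Setting $\zeta=1$
in~(\ref{line-eq}), we find that for every $z$,
\[
\big| \E[p(\Enc(z))] - q(z) \big| \le \sum_{j>d} |q_j(z)|
\le 2 \cdot 2^d \cdot \tfrac43 \cdot 4^{-d} \le 3 \cdot 2^{-d}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{uniform-lem}]
For $T \subseteq [1,m]$, let $S(T,\pi) = \{2i-1+\pi_i : i \in T\}$. For
$M = (\pi,\omega)$ we have $\chi_T(x|M) = \chi_T(\omega)\chi_{S(T,\pi)}(x)$, so
\[
\E_x[\nu(x|M)\,h(x)] = \sum_{|T| \ge d} \nu_T\, \chi_T(\omega)\, h_{S(T,\pi)} .
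\]
The characters $\chi_T(\omega)$ are orthonormal and $|\nu_T| \le 1$. Hence the
squared norm of this vector, averaged over $\omega$, is at most
$\sum_{|T| \ge d} \|h_{S(T,\pi)}\|^2$. A set $S$ can equal $S(T,\pi)$ for at most
one $T$, and it then does so with probability $2^{-|T|}$ over $\pi$. So the
average over $\pi$ is at most $2^{-d} \sum_S \|h_S\|^2 \le 2^{-d}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{field-lem}]
For $j \ge 1$, let $\eta_j$ be the supremum of
\[
\big\| \E_{y_1,\dots,y_j}[ \chi(y_1 \cdots y_j)\, A_1 \otimes \dots \otimes A_j ]
\big\|
\]
over all nontrivial additive characters $\chi$ of $\mathbb{F}_{2^n}$ and all
contractions $A_i = A_i(y_1,\dots,y_j)$ such that $A_i$ does not depend on $y_i$.
We have $\eta_1 = 0$.

Let $j \ge 2$, let $\varphi$ be a unit vector, and put
$W = A_1 \otimes \dots \otimes A_{j-1} \otimes I$. Let $W'$ be the same operator
with $y_j$ replaced by an independent copy $y_j'$. Since $A_j$ is a contraction
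that does not depend on $y_j$,
\begin{align*}
\big\| \E[ \chi(y_1 \cdots y_j)\,(A_1 \otimes \dots \otimes A_j)\varphi ] \big\|^2
&\le \E_{y_1,\dots,y_{j-1}} \big\| \E_{y_j}[ \chi(y_1 \cdots y_j)\, W\varphi ]
\big\|^2 \\
&= \E_{y_j,y_j'} \Big\langle \varphi,\;
\E_{y_1,\dots,y_{j-1}} \big[ \chi\big((y_j+y_j')\,y_1 \cdots y_{j-1}\big)\,
(W')^\dagger W \big] \varphi \Big\rangle .
\end{align*}
If $y_j \ne y_j'$, then $y \mapsto \chi((y_j+y_j')y)$ is a nontrivial character.
Moreover, the $i$-th tensor factor of $(W')^\dagger W$ is a contraction that does
not depend on $y_i$. The inner product is then at most $\eta_{j-1}$ in absolute
value. If $y_j=y_j'$, it is at most 1. Hence $\eta_j^2 \le \eta_{j-1} + 2^{-n}$,
and by induction $\eta_j \le 2 \cdot 2^{-n/2^{j-1}}$.

We now turn to the statement of the lemma. We have
\[
1_{\phi(\oy)=M} - 4^{-m} = 4^{-m} \sum_{\emptyset \ne S \subseteq [1,2m]}
\chi_S(M)\, \chi_S(\hat y_1 \cdots \hat y_k),
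\]
and each $\chi_S$ here is a nontrivial additive character of $\mathbb{F}_{2^n}$.
So it is enough to bound the norm of
$\E[\chi_S(\hat y_1 \cdots \hat y_k)\, A_1 \otimes \dots \otimes A_k]$ for each
such $S$.

Renumber the players so that $A_i = I$ for $i>J$, and fix $y_{J+1},\dots,y_k$.
The product $\gamma = \hat y_{J+1} \cdots \hat y_k$ is nonzero, so
$y \mapsto \chi_S(\gamma y)$ is a nontrivial character. Except with probability at
most $J2^{-n}$, we have $\hat y_i = y_i$ for all $i \le J$. The norm is therefore
at most $\eta_J + 2J \cdot 2^{-n}$. Since $J \le \log n \le 2^{n/2}$ and $J\ge1$,
each of these two terms is at most $2 \cdot 2^{-n/2^J}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{as}
S.~Aaronson and Y.~Shi.
Quantum lower bounds for the collision and the element distinctness problems.
\emph{J. ACM}, 51(4):595--605, 2004.

\bibitem{amb}
A.~Ambainis.
Polynomial degree and lower bounds in quantum complexity: collision and element
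distinctness with small range.
\emph{Theory of Computing}, 1:37--46, 2005.

\bibitem{bfs}
L.~Babai, P.~Frankl and J.~Simon.
Complexity classes in communication complexity theory.
In \emph{FOCS}, 1986.

\bibitem{bns}
L.~Babai, N.~Nisan and M.~Szegedy.
Multiparty protocols, pseudorandom generators for logspace, and time-space
trade-offs.
\emph{J. Comput. Syst. Sci.}, 45(2):204--232, 1992.

\bibitem{bbbll}
T.~Bannink, J.~Bri\"et, H.~Buhrman, F.~Labib and T.~Lee.
Bounding quantum-classical separations for classes of nonlocal games.
In \emph{STACS}, 2019.

\bibitem{bdpw}
P.~Beame, M.~David, T.~Pitassi and P.~Woelfel.
Separating deterministic from randomized multiparty communication complexity.
\emph{Theory of Computing}, 6:201--225, 2010.

\bibitem{bt}
M.~Bun and J.~Thaler.
A nearly optimal lower bound on the approximate degree of $\mathrm{AC}^0$.
In \emph{FOCS}, 2017. arXiv:1703.05784.

\bibitem{cfl}
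A.~K. Chandra, M.~L. Furst and R.~J. Lipton.
Multi-party protocols.
In \emph{STOC}, 1983.

\bibitem{ca}
A.~Chattopadhyay and A.~Ada.
Multiparty communication complexity of disjointness.
ECCC Report TR08-002, 2008.

\bibitem{dp}
M.~David and T.~Pitassi.
Separating NOF communication complexity classes RP and NP.
arXiv:0802.3860, 2008.

\bibitem{dpv}
M.~David, T.~Pitassi and E.~Viola.
Improved separations between nondeterministic and randomized multiparty
communication.
\emph{ACM Trans. Comput. Theory}, 1(2), 2009.

\bibitem{dl}
R.~A. DeVore and G.~G. Lorentz.
\emph{Constructive Approximation}. Springer, 1993.

\bibitem{bpp-np}
\emph{An explicit and optimal separation of BPP from NP in number-on-forehead
communication complexity}.
Preprint, arXiv:2612.17397, 2026.

\bibitem{fg}
J.~Ford and A.~G\'al.
Hadamard tensors and lower bounds on multiparty communication complexity.
\emph{Computational Complexity}, 22(3):595--622, 2013.

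\bibitem{ikos}
Y.~Ishai, E.~Kushilevitz, R.~Ostrovsky and A.~Sahai.
Cryptography from anonymity.
In \emph{FOCS}, 2006.

\bibitem{jus}
J.~Justesen.
A class of constructive asymptotically good algebraic codes.
\emph{IEEE Trans. Inform. Theory}, 18(5):652--656, 1972.

\bibitem{klm}
Z.~Kelley, S.~Lovett and R.~Meka.
Explicit separations between randomized and deterministic number-on-forehead
communication.
In \emph{STOC}, 2024. arXiv:2308.12451.

\bibitem{ls}
T.~Lee and A.~Shraibman.
Disjointness is hard in the multiparty number-on-the-forehead model.
\emph{Computational Complexity}, 18(2):309--336, 2009.

\bibitem{ns}
N.~Nisan and M.~Szegedy.
On the degree of Boolean functions as real polynomials.
\emph{Computational Complexity}, 4:301--313, 1994.

\bibitem{ps}
V.~V. Podolskii and A.~A. Sherstov.
Inner product and set disjointness: beyond logarithmically many parties.
\emph{ACM Trans. Comput. Theory}, 12(4), 2020.

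\bibitem{rs}
A.~A. Razborov and A.~A. Sherstov.
The sign-rank of $\mathrm{AC}^0$.
\emph{SIAM J. Comput.}, 39(5):1833--1855, 2010.

\bibitem{she-pm}
A.~A. Sherstov.
The pattern matrix method.
\emph{SIAM J. Comput.}, 40(6):1969--2000, 2011.

\bibitem{she-dir}
A.~A. Sherstov.
Communication lower bounds using directional derivatives.
\emph{J. ACM}, 61(6), 2014.

\bibitem{she-dnf}
A.~A. Sherstov.
The approximate degree of DNF and CNF formulas.
In \emph{STOC}, 2022. Full version: arXiv:2209.01584.

\bibitem{shoup}
V.~Shoup.
New algorithms for finding irreducible polynomials over finite fields.
\emph{Math. Comp.}, 54:435--447, 1990.

\end{thebibliography}

\end{document}
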